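\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Spectral independence for arbitrary pairs of compact groups}
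\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G,H$ be compact groups and let $\mu$ be a symmetric probability measure on $G\times H$ whose marginals have a spectral gap. We determine all pairs $(G,H)$ for which this forces $\mu$ to have a spectral gap. Besides common quotients, the only obstructions are characters of large order, and alternating, symmetric or compact classical quotients of nearly equal degree. For finite simple groups of Lie type we compute the gap of $\mu$ up to a factor independent of the rank.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a compact group, always assumed metrizable, and let $\mu$ be a symmetric Borel probability measure on $G$. Convolution by $\mu$ is a self-adjoint operator $T_\mu$ on the space $L^2_0(G)$ of functions of mean zero. Put
$$\gap(\mu)=1-\sup\operatorname{spec}(T_\mu).$$
For a measure $\mu$ on a product $G\times H$ of nontrivial compact groups, denote the marginals by $\mu_G$ and $\mu_H$. Following \cite{GMM24}, we call $G$ and $H$ \emph{spectrally independent} if every symmetric $\mu$ with $\gap(\mu_G)>0$ and $\gap(\mu_H)>0$ has $\gap(\mu)>0$.

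The method of Bourgain and Gamburd \cite{BG08} has produced spectral gaps in many simple groups, finite or compact; see for instance \cite{BdS16,BB26}. Passing from simple groups to their products is a separate difficulty, because the two coordinates of a walk can be strongly correlated. Lindenstrauss and Varj\'u \cite{LV16} asked whether the gap on $\mathrm{SL}_2(\mathbb F_p)\times\mathrm{SL}_2(\mathbb F_p)$ can be estimated from the gaps on the factors. Salehi Golsefidy and Srinivas answered this in \cite{GS24}, and then extended their result to quasirandom groups. We quote the extension in the form given by Sabatini \cite{Sab26}, who used it to reduce expansion in quasirandom groups to their simple quotients.

\begin{thmx}[\cite{GS25}]\label{GS}
Let $G,H$ be finite groups with trivial center such that every nontrivial irreducible representation of $G\times H$ has dimension at least $|G\times H|^{a}$. Suppose that in each factor, the normal closure of any element $x$ consists of products of at most $b$ conjugates of $x^{\pm1}$. If $\mu$ is uniform on a symmetric generating set $S$ of $G\times H$, then
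$$\gap(\mu)\gg_{a,b,|S|}\min\{\gap(\mu_G),\gap(\mu_H)\}.$$
\end{thmx}

Among finite simple groups, this covers groups of Lie type of bounded rank. For infinite groups, Salehi Golsefidy, Mallahi-Karai and Mohammadi proved:

\begin{thmx}[\cite{GMM24}]\label{GMM}
Let $G,H$ be compact open subgroups of almost simple real or $p$-adic algebraic groups, and assume that they are not locally isomorphic. If the support of $\mu$ generates a dense subgroup of $G\times H$ and both marginals have a spectral gap, then so does $\mu$.
\end{thmx}

They observe that spectrally independent groups have no nontrivial common quotient, and they show by examples that the converse fails. This leaves the general problem:

\begin{question}\label{Q}
Which pairs of compact groups are spectrally independent?
\end{question}

To state the answer we need four \emph{series} of groups, indexed by a \emph{degree} $n\geq 9$:
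$$\{\Alt(n),\Sym(n)\},\qquad \{\mathrm{PU}(n)\},\qquad \{\mathrm{PSO}(n),\mathrm{PO}(n)\},\qquad \{\mathrm{PSp}(n)\}.$$
In the last series $n$ is even, and $\mathrm{Sp}(n)\subset \mathrm U(n)$ is the compact symplectic group. Our main theorem settles Question \ref{Q}.

\begin{theorem}\label{main}
Two compact groups $G,H$ fail to be spectrally independent if and only if at least one of the following holds.
\begin{enumerate}
\item They have a nontrivial common quotient.
\item Both abelianizations have infinite exponent.
\item They have quotients in one and the same series, of degrees $n_i$ and $m_i$ respectively, with $n_i\to\infty$ and $n_i/m_i\to1$.
\end{enumerate}
\end{theorem}

The proof also handles common quotients, and it is uniform in the groups. For $\mu$ on $G\times H$, let
$$\eta(\mu)=\inf_{\phi,\psi}\mu\{(g,h):\phi(g)\neq\psi(h)\},$$
where $\phi,\psi$ range over epimorphisms from $G,H$ onto the same finite simple group, possibly cyclic. Put $\eta(\mu)=1$ if there are none.

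\begin{theorem}\label{main1}
For every $d$ there is $c(d)>0$ with the following property. Let $G$ be a finite or profinite group with no quotient $\mathbb Z/n\mathbb Z$, $\Alt(n)$ or $\Sym(n)$ with $n>d$. Let $H$ be any compact group and $\mu$ any symmetric probability measure on $G\times H$. Then
$$c(d)\,M\leq\gap(\mu)\leq 2M,\qquad\text{where } M=\min\{\gap(\mu_G),\gap(\mu_H),\eta(\mu)\}.$$
\end{theorem}

If $\mu$ is uniform on a generating set $S$, then $\eta(\mu)\geq1/|S|$. One can take $d=8$ for all finite simple groups of Lie type, which removes the restriction on the rank in Theorem \ref{GS}:

\begin{corollary}\label{cor1}
There is an absolute constant $C$ such that if $G_1,\dots,G_k$ are finite simple groups of Lie type, and $\mu$ is uniform on a symmetric generating set $S$ of their product, then
$$\gap(\mu)\geq k^{-C}\min\{|S|^{-1},\gap(\mu_{G_1}),\dots,\gap(\mu_{G_k})\}.$$
\end{corollary}

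In Theorem \ref{GMM}, we can allow the two groups to be locally isomorphic, and one of them to be arbitrary.

\begin{theorem}\label{main2}
Let $G$ be a compact Lie group or a topologically finitely generated virtually pro-$p$ group, with finite abelianization. Let $H$ be any compact group. If the support of a symmetric $\mu$ generates a dense subgroup of $G\times H$ and both marginals have a spectral gap, then so does $\mu$.
\end{theorem}

This applies to compact $p$-adic analytic groups with perfect Lie algebra, and to groups such as $\mathrm{SL}_3(\mathbb F_p[[t]])$. It also reduces the spectral gap problem for compact semisimple Lie groups to the simple case, with no arithmetic assumption on the measure.

\begin{corollary}\label{cor2}
Let $\mu$ be a symmetric probability measure on a compact connected semisimple Lie group, whose support generates a dense subgroup. Then $\mu$ has a spectral gap if and only if its image in each simple factor of the adjoint group has one.
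\end{corollary}

Our starting point is the gluing technique of Tang and Zhang \cite{TZ23}, developed for super approximation in $\mathrm{SL}_2\times\mathrm{SL}_2$. They treat a set which is large in each factor as a map from one factor to the other. Either this map is far from multiplicative, and the set grows, or it can be corrected to a homomorphism, from which the walk escapes. We use the same dichotomy, but we extract the map from an almost invariant vector. For this reason no product theorem or quasirandomness is needed. We do use the classification of finite simple groups. As a by-product, Theorem \ref{main1} with $d=12$ covers $\mathrm{SL}_2(\mathbb Z/q\mathbb Z)\times\mathrm{SL}_2(\mathbb Z/q\mathbb Z)$ uniformly in $q$, a case asked about in \cite{TZ23}.

\section{Notations and methodology}\label{method}

Homomorphisms and actions are continuous, and representations are unitary and finite dimensional. A $G$-set is finite and nonempty. We write $V_\pi$ for the space of a representation $\pi$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. For a compact simple Lie algebra $\fs$, the identity component of $\Aut(\fs)$ is denoted by $\Int(\fs)$.

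Representations of $G$ or $H$ are regarded as representations of $G\times H$. In particular, if $\pi$ is a representation of $G$ and $\sigma$ one of $H$, then $(g,h)$ acts on $\Hom(V_\pi,V_\sigma)$ by $T\mapsto\sigma(h)T\pi(g)^{-1}$. For a vector $v$, let $\Av(v)$ be its projection to the fixed vectors, and define the seminorm
$$D(v)=\Big(\int\|sv-v\|^2\,d\mu(s)\Big)^{1/2}\leq2\|v\|.$$
By the Peter--Weyl theorem, $\gap(\mu)$ is the largest constant for which
\begin{equation}\label{poincare}
D(v)^2\geq2\gap(\mu)\,\|v-\Av(v)\|^2
\end{equation}
holds in all representations. In a representation of $H$ alone, \eqref{poincare} holds with $\gap(\mu_H)$, and likewise for $G$. If $K$ is a proper open subgroup, then applying \eqref{poincare} to a point mass on the coset space gives
\begin{equation}\label{escape}
1-\mu(K)\geq\tfrac12\gap(\mu).
\end{equation}

Apart from the examples in Section \ref{examples}, all our results follow from the next proposition.

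\begin{proposition}\label{key}
For every $0<\theta\leq\frac1{10}$ there is $\eps>0$ such that the following holds. Let $G,H$ be compact groups and let $\mu$ be a symmetric probability measure on $G\times H$ with
\begin{equation}\label{half}
\gap(\mu_G)\geq\tfrac12,\qquad\gap(\mu_H)\geq\tfrac12,
\end{equation}
and $\gap(\mu)<\eps$. Then one of the following occurs.
\begin{enumerate}
\item[(a)] There are epimorphisms $\phi,\psi$ from $G,H$ onto a finite simple group $K$ with $\mu\{\phi(g)\neq\psi(h)\}\leq\theta$.
\item[(b)] There are epimorphisms $\phi,\psi$ from $G,H$ onto a group $K=\Int(\fs)$ with $\int\|\phi(g)-\psi(h)\|_2^2\,d\mu\leq\theta$.
\item[(c)] Both groups have a character of order at least $1/\theta$, possibly infinite.
\item[(d)] The groups have quotients in the same series, of degrees $n,m\geq1/\theta$, with $|n-m|\leq\theta\min\{n,m\}$.
\end{enumerate}
\end{proposition}

To arrange \eqref{half}, we use the measures $\mu_t=e^{-t}\sum_{k\geq0}t^k\mu^{*k}/k!$. We have $\gap(\mu_t)=1-e^{-t\gap(\mu)}$, and the same formula holds for the marginals. So if $\gamma=\min\{\gap(\mu_G),\gap(\mu_H)\}>0$, then $\mu_t$ satisfies \eqref{half} for $t\geq1/\gamma$.

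\begin{proof}[Proof of Theorem \ref{main}, ``only if'' part]
Suppose $\gamma>0$ and $\gap(\mu)=0$. Proposition \ref{key} applies to $\mu_{1/\gamma}$ for every $\theta$. If there is no nontrivial common quotient, then along a sequence $\theta\to0$ either (c) holds, or (d) holds with a fixed series. This gives (2) or (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The gap of $\mu$ is at most that of each marginal. It is at most $2\eta(\mu)$ by \eqref{escape}, applied to the subgroups $\{\phi(g)=\psi(h)\}$.

For the lower bound, take $\eps$ from Proposition \ref{key} with $\theta=1/(d+10)$. We may assume $\gap(\mu)<\eps\gamma$. Choose any $\lambda$ with $\gap(\mu)<\lambda\leq\eps\gamma$, and put $t=\eps/\lambda$. Proposition \ref{key} applies to $\mu_t$, and the hypothesis on $G$ leaves only (a). Let $G\times H$ act on $K$ by $x\mapsto\phi(g)x\psi(h)^{-1}$, and let $f=\mu_t*\delta_1\in\ell^2(K)$. Then $f(1)\geq0.9$, and $0\le f(x)\leq0.1$ for $x\neq1$. Computing $D$ with respect to $\mu$ and using the spectral theorem,
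$$0.64\,\mu\{\phi(g)\neq\psi(h)\}\leq D(f)^2\leq2\sup_{x\geq0}xe^{-2tx}=\frac1{et}.$$
Hence $\eta(\mu)\leq1/t=\lambda/\eps$. Letting $\lambda$ decrease to $\gap(\mu)$ proves the theorem with $c(d)=\eps$.
\end{proof}

Corollary \ref{cor1} follows by halving the set of factors $\lceil\log_2k\rceil$ times, since every subproduct satisfies the hypothesis of Theorem \ref{main1} with $d=8$.

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose $\gap(\mu)=0$. Replace $\mu$ by $\mu_{1/\gamma}$ and apply Proposition \ref{key} with $\theta\to0$. The group $G$ has no characters of arbitrarily large order and no quotients of arbitrarily large degree, so (a) or (b) occurs for small $\theta$.

There are only finitely many possibilities for $\ker\phi$. Indeed, if $G$ is a Lie group, then $\phi$ factors through the group of components or is the action on a simple ideal of the Lie algebra. In the other case $\ker\phi$ contains the Frattini subgroup, which is open. So we may fix $K$ and $\phi$, and obtain a sequence $\psi_i$.

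Fix a nontrivial irreducible representation $\tau$ of $K$. The identity map, as an element of $\Hom(V_{\tau\phi},V_{\tau\psi_i})$, has $D\to0$. By Lemma \ref{match}(3) below, the $\tau\psi_i$ are eventually all equivalent to one representation $\sigma$. By compactness, $D$ vanishes on a unit vector of $\Hom(V_{\tau\phi},V_\sigma)$. This vector is fixed by the support of $\mu$, hence by $G\times H$. But the representation is irreducible and nontrivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
A gap passes to quotients. Conversely, Theorem \ref{main2} and induction give a gap on the adjoint group. Let $v$ be a unit vector in a nontrivial irreducible representation $V$, so $\dim V\geq2$. The projection $p$ onto $\mathbb Cv$ has $D(p)\leq2D(v)$, and its distance from the scalars is at least $1/\sqrt2$. Since $\End(V)$ is a representation of the adjoint group, \eqref{poincare} bounds $D(v)$ from below.
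\end{proof}

\subsection{Sketch of proof for Proposition \ref{key}}
An almost invariant vector is an almost intertwining operator between irreducible representations $\pi$ of $G$ and $\sigma$ of $H$. By \eqref{half} it is close to a multiple of an isometry. We then say that $\pi$ is \emph{linked} to $H$. The main observation is that \emph{every} constituent of a bounded tensor power of $\pi\oplus\bar\pi$ is again linked, however small its dimension (Section \ref{rw}). This lets us replace $\pi$ by a representation that we understand.

Suppose a permutation representation $\ell^2(X)$ is linked. Using the gap on $H$, we attach to every $h\in H$ a permutation of $X$ which almost preserves each $G$-invariant relation of bounded arity. If $X$ is a regular orbit, an affine space or a projective space, these permutations can be corrected to a homomorphism, and (a) follows. If $G$ acts as an alternating or symmetric group, (d) follows (Section \ref{gluing}). In Section \ref{descent} we show that every nontrivial action leads to one of these four in a bounded number of steps. What remains are characters and adjoint representations of simple Lie algebras, which are treated in Section \ref{proof}.

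\section{Preliminaries on combinatorics}\label{cb}

The first ingredient is the dichotomy behind the gluing in \cite{TZ23}. It goes back to the linearity test of \cite{BLR93}; see also \cite[Corollary 6.9]{Bou08}.

\begin{proposition}[{\cite[Proposition 3.1]{TZ23}}]\label{BLR}
Let $f:G_1\to G_2$ be a map between finite groups and let $0<\eps<\frac1{1600}$. If $f(xy)=f(x)f(y)$ for at least $(1-\eps)|G_1|^2$ pairs, then $f$ agrees with a homomorphism on more than $(1-\sqrt\eps)|G_1|$ points.
\end{proposition}

We use three consequences of the classification of finite simple groups.

\begin{theorem}\label{perm}
Let $L\leq\Sym(X)$ be a finite permutation group.
\begin{enumerate}
\item If $L$ is $6$-transitive, then $L\supset\Alt(X)$ \emph{(see \cite{Cam99})}.
\item If $L$ is primitive, $L\not\supset\Alt(X)$, and $|X|$ exceeds an absolute constant, then some subset of $X$ has trivial setwise stabilizer \emph{\cite{CNS84}}.
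\item If $L$ is primitive, then some tuple of at most $2\log|L|/\log|X|+24$ points has trivial stabilizer \emph{\cite{HLM19}}.
\end{enumerate}
\end{theorem}

We also use standard facts on a large finite simple group $\Sigma$ of Lie type over $\mathbb F_q$; see \cite{GLS98,KL90}. Automorphisms permute the maximal parabolic subgroups. Each of these is a maximal subgroup with nontrivial unipotent radical.
\begin{itemize}
\item If the rank is bounded, then $\Sigma$ has boundedly many orbits on pairs of parabolic subgroups, proper parabolic subgroups have index at least $q$, and $|\Aut(\Sigma)|\leq q^{O(1)}$.
\item If the rank is large, then $\Sigma$ is classical. Its natural module $V$ carries no form, or a nondegenerate alternating, Hermitian or quadratic form; odd dimensional orthogonal groups in characteristic $2$ are regarded as symplectic. The stabilizer of a singular point of $\mathbb P(V)$ is a maximal parabolic subgroup, and $\Sigma$ has at most three orbits on pairs of singular points. In the linear case all points count as singular. We have $\Aut(\Sigma)\leq\mathrm{P\Gamma L}(V)$, except that in the linear case there are also the automorphisms exchanging points and hyperplanes.
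\end{itemize}

Let $N=\Sigma_1\times\dots\times\Sigma_m$ be a nonabelian minimal normal subgroup of a finite group $L$, with simple factors $\Sigma_j$. The \emph{support} of an irreducible $N$-module is the set of $j$ for which $\Sigma_j$ acts nontrivially. For a representation $V$ of $L$ and $I\subset\{1,\dots,m\}$, let $E_I(V)$ be the sum of the irreducible $N$-submodules of $\End(V)$ with support $I$. These subspaces are pairwise orthogonal, and $L$ permutes them as it permutes the sets $I$.

\begin{lemma}\label{support}
If $V$ is faithful, then $E_{\{j\}}(V)\neq0$ for all $j$. If $L\leq\Sym(X)$ is primitive, then $E_I(\ell^2(X))\neq0$ for all $I$.
\end{lemma}

\begin{proof}
Suppose $V$ contains an irreducible $N$-module $\bigotimes V_j$ with support $J$. Splitting each $\End(V_j)$ into scalars and traceless operators shows that $E_I(V)\neq0$ for all $I\subset J$. This proves the first claim.

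For the second, we need an irreducible $N$-module of full support with a nonzero vector fixed by a point stabilizer $N_x$. Since $N$ is transitive on $X$, we have $L=NL_x$, so $L_x$ permutes the factors transitively. Thus the projections of $N_x$ to the $\Sigma_j$ are all proper or all surjective. In the first case, take for each $V_j$ a nontrivial module with a vector fixed by the projection.

In the second case, by Scott's lemma \cite{Sco80}, $N_x$ is a product of full diagonal subgroups over a partition of $\{1,\dots,m\}$. No part is a singleton, since $N_x$ contains no nontrivial normal subgroup of $N$. Refining the partition only enlarges this product, so we may assume all parts have size $2$ or $3$. On such a part use $\tau\otimes\bar\tau$ or $\tau\otimes\bar\tau\otimes\bar\tau'$, where $\tau$ is nontrivial and irreducible, and $\tau'$ is a nontrivial constituent of $\tau\otimes\bar\tau$.
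\end{proof}

The last lemma is the argument of Burnside and Brauer \cite{Bra64}.

\begin{lemma}\label{BB}
Let $X$ be a finite orbit in a representation $V$ of $G$, and suppose $G$ has at most $r$ orbits on $X\times X$. Then $\ell^2(X)$ embeds in $\bigoplus_{j=0}^rV^{\otimes j}$.
\end{lemma}

\begin{proof}
For distinct $x,y\in X$, the number $\langle x,y\rangle$ takes at most $r$ values, all different from the common value of $\|x\|^2$. So there is a polynomial $p$ of degree at most $r$ with $p(\langle x,y\rangle)=\delta_{xy}$. If $\sum_xc_xx^{\otimes j}=0$ for all $j\leq r$, then pairing with $y^{\otimes j}$ gives $c_y=\sum_xc_xp(\langle x,y\rangle)=0$. Hence the equivariant map $\delta_x\mapsto(x^{\otimes j})_{j\leq r}$ is injective.
\end{proof}

\section{Preliminaries on random walks}\label{rw}

In Sections \ref{rw}--\ref{proof} we assume \eqref{half}. Thus, in a representation of $H$ alone,
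\begin{equation}\label{P}
\|v-\Av(v)\|\leq D(v),\qquad\sup_{h\in H}\|hv-v\|\leq2D(v),
\end{equation}
and similarly for $G$.

Irreducible representations $\pi$ of $G$ and $\sigma$ of $H$ are called \emph{$\eps$-matched} if $D(T)\leq\eps\|T\|_2$ for some nonzero $T\in\Hom(V_\pi,V_\sigma)$. Taking adjoints shows that this relation is symmetric. The use of $|T|$ in the next proof is familiar from amenable representations and quantum expanders \cite{Bek90,Pis14}.

\begin{lemma}\label{match}
Let $\pi,\sigma$ be $\eps$-matched with $\eps\leq\frac1{100}$, and let $d=\dim\pi$.
\begin{enumerate}
\item There is a partial isometry $U:V_\pi\to V_\sigma$ with $\rank U\geq(1-9\eps^2)d$ and $D(U)\leq7\eps\sqrt d$.
\item There is an isometry $\tilde U:V_\pi\to V_\sigma\oplus\mathbb C^d$, with $H$ acting trivially on $\mathbb C^d$, such that $D(\tilde U)\leq7\eps\sqrt d$.
\item If $\pi$ is also $\eps$-matched with $\sigma'$, then $\sigma'\cong\sigma$.
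\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $\|T\|_2^2=d$. We have $|\sigma(h)T\pi(g)^{-1}|=\pi(g)|T|\pi(g)^{-1}$. The Araki--Yamagami inequality $\||A|-|B|\|_2\leq\sqrt2\|A-B\|_2$ \cite{AY81} therefore gives $D(|T|)\leq\eps\sqrt{2d}$. By \eqref{P} and Schur's lemma, $|T|$ is within $\eps\sqrt{2d}$ of a nonnegative scalar. Comparing norms, we get $\||T|-1\|_2\leq3\eps\sqrt d$. In particular $\dim\ker T\leq9\eps^2d$.

Let $T=U|T|$ be the polar decomposition, and extend $U$ to $\tilde U$ by embedding $\ker T$ in $\mathbb C^d$. Both operators are within $3\eps\sqrt d$ of $T$, which gives (1) and (2).

For (3), let $U'$ be the partial isometry for $\sigma'$. Then $D(U'U^*)\leq14\eps\sqrt d$, while $\|U'U^*\|_2^2\geq(1-18\eps^2)d$. By \eqref{P}, $\Av(U'U^*)$ is a nonzero intertwiner from $\sigma$ to $\sigma'$.
\end{proof}

\begin{lemma}\label{tensor}
Let $\pi_1,\dots,\pi_k$ be irreducible representations of $G$ of dimensions $d_j$, and let $E\subset\bigotimes V_{\pi_j}$ be a $G$-invariant subspace.
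\begin{enumerate}
\item If $B_i$ are linear maps on $V_{\pi_i}$, and $B_i$ is a contraction for $i\neq j$, then
$$\big\|(B_1\otimes\dots\otimes B_k)|_E\big\|_2^2\leq\frac{\dim E}{d_j}\|B_j\|_2^2.$$
\item If $A_j$ are contractions from $V_{\pi_j}$ to representations of $H$ with $D(A_j)\leq\eps\sqrt{d_j}$, then
$$D\big((A_1\otimes\dots\otimes A_k)|_E\big)\leq k\eps\sqrt{\dim E}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be the projection onto $E$. The left side of (1) is at most $\tr\big(p\,(1\otimes\dots\otimes B_j^*B_j\otimes\dots\otimes1)\big)$. The partial trace of $p$ over all factors but the $j$-th commutes with $\pi_j$, so it is the scalar $\dim E/d_j$. This proves (1).

For (2), write $\bigotimes(sA_j)-\bigotimes A_j$ as a telescoping sum of $k$ terms. Apply (1) to each, with $B_j=sA_j-A_j$, and use the triangle inequality in $L^2(\mu)$.
\end{proof}

\subsection{The standing assumption}\label{standing}
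Suppose Proposition \ref{key} fails for some $\theta$. Then there is a sequence of triples $(G,H,\mu)$ satisfying \eqref{half}, with $\gap(\mu)\to0$, for which none of (a)--(d) holds. We fix such a sequence until the end of Section \ref{proof}, and suppress its index. The symbols $o(\cdot)$, $O(\cdot)$, $\sim$ and the word ``bounded'' refer to this sequence. Assertions are meant for all large indices, so in proving them by contradiction we may pass to subsequences freely. The assumption is symmetric, so everything proved for $G$ also holds for $H$.

For an irreducible representation $\pi$ of $G$, let $\ell(\pi)$ be the infimum of $D(A)/\sqrt{\dim\pi}$ over all isometries $A$ from $V_\pi$ into representations of $H$. A representation of $G$ is \emph{linked} if the maximum of $\ell$ over its irreducible constituents is $o(1)$. A $G$-set $X$ is \emph{linked} if $\ell^2(X)$ is. Two irreducible representations which are $o(1)$-matched are called \emph{partners}.

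\begin{lemma}\label{linked}
\begin{enumerate}
\item Trivial representations are linked. Conjugates, subrepresentations, and direct sums and tensor products of boundedly many linked representations are linked.
\item An irreducible $\pi$ is linked if and only if it has a partner $\sigma$. The partner is unique and linked, $\dim\sigma\sim\dim\pi$, and $\sigma$ is trivial only if $\pi$ is.
\item In this case, the partner of any constituent of $\pi\otimes\bar\pi$ occurs in $(\sigma\oplus1)\otimes(\bar\sigma\oplus1)$.
\item Let $U$ be as in Lemma \ref{match}. If $\xi\in V_\pi^{\otimes3}$ is a $G$-fixed unit vector, then $U^{\otimes3}\xi$ is within $o(1)$ of an $H$-fixed unit vector, which is symmetric or alternating if $\xi$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{tensor}(2). If $A$ is an isometry with $D(A)\leq\eps\|A\|_2$, then one of its nonzero components in the irreducible summands of the target satisfies the same inequality. With Lemma \ref{match}, this proves (2). The same remark, applied to restrictions of the tensor product of $\tilde U$ with its conjugate, proves (3).

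For (4), apply Lemma \ref{tensor} to $E=\mathbb C\xi$. Its first part, with $B_j=1-U^*U$ and telescoping, gives $\|U^{\otimes3}\xi\|=1-o(1)$. Its second part gives $D(U^{\otimes3}\xi)=o(1)$. Now use \eqref{P}, noting that $\Av$ commutes with permutations of the factors.
\end{proof}

\begin{lemma}\label{sets}
Invariant subsets, equivariant images, and products and disjoint unions of boundedly many linked $G$-sets are linked. Moreover, in a linked representation $V$, the following $G$-sets are linked:
\begin{enumerate}
\item any family of nonzero pairwise orthogonal subspaces permuted by $G$;
\item any finite orbit $X$ such that $G$ has boundedly many orbits on $X\times X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{linked}(1). In (1), the projections onto the subspaces are orthogonal vectors of $\End(V)$ permuted by $G$. Part (2) follows from Lemma \ref{BB}.
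\end{proof}

\section{A gluing technique for finite actions}\label{gluing}

The goal of this section is the following.

\begin{proposition}\label{glue}
There is no linked $G$-set $X$, with nontrivial action, of any of these kinds.
\begin{enumerate}
\item $X$ is a regular orbit of a quotient of $G$, or $|X|$ is bounded.
\item $X$ is a vector space over a prime field, and $G$ acts by affine maps.
\item $X=\mathbb P(V)$ with $\dim V\to\infty$, and $G$ acts through $\mathrm{P\Gamma L}(V)$.
\item The image of $G$ contains $\Alt(X)$.
\end{enumerate}
\end{proposition}

We first construct an approximate action of $H$. For permutations $a,b$ of $X$, let $\rho(a,b)$ be the proportion of points where they differ.

\begin{lemma}\label{action}
Let $X$ be a linked $G$-set. There is a Borel map $h\mapsto W_h\in\Sym(X)$, trivial near the identity, with the following properties, uniformly in $h,h'\in H$.
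\begin{enumerate}
\item[(i)] $\rho(W_{hh'},W_hW_{h'})=o(1)$.
\item[(ii)] If $k$ is fixed and $\mathbf x\in X^k$ is random with a $G$-invariant law, then $W_h\mathbf x\in G\mathbf x$ with probability $1-o(1)$.
\item[(iii)] $\int\rho(W_h,g)\,d\mu(g,h)=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $X$ into orbits and the $\ell^2$-space of each orbit into irreducibles, and take the direct sum of the corresponding isometries. We obtain orthonormal vectors $(u_x)_{x\in X}$ in a representation of $H$, and $\eps=o(1)$, such that on each orbit the average of $\int\|hu_x-u_{gx}\|^2d\mu$ is at most $\eps^2$.

Set $W_hx=y$ whenever $|\langle hu_x,u_y\rangle|>0.9$. By Bessel's inequality this defines a partial injection, which we extend to a permutation by a fixed rule. The resulting map is Borel and trivial near $1$. Property (iii) follows from Markov's inequality.

Let $O\subset X^k$ be a $G$-orbit. For $\mathbf x\in O$ put $w_{\mathbf x}=u_{x_1}\otimes\dots\otimes u_{x_k}$, and let
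$$\xi=|O|^{-1/2}\sum_{\mathbf x\in O}w_{\mathbf x}^{\otimes3}.$$
Each coordinate of $\mathbf x$ is uniform on an orbit, so the average of $\int\|hw_{\mathbf x}-w_{g\mathbf x}\|^2d\mu$ over $O$ is at most $k^2\eps^2$. Write $(hw_{\mathbf x})^{\otimes3}-w_{g\mathbf x}^{\otimes3}$ as a telescoping sum of three terms. Terms of the same type are orthogonal for distinct $\mathbf x$, so $D(\xi)\leq3k\eps$. By \eqref{P}, for \emph{every} $h\in H$,
$$1-18k^2\eps^2\leq|\langle h\xi,\xi\rangle|\leq\frac1{|O|}\sum_{\mathbf x,\mathbf y\in O}|\langle hw_{\mathbf x},w_{\mathbf y}\rangle|^3\leq\frac1{|O|}\sum_{\mathbf x\in O}\max_{\mathbf y\in O}|\langle hw_{\mathbf x},w_{\mathbf y}\rangle|.$$
So for all but $o(|O|)$ tuples $\mathbf x$, there is $\mathbf y\in O$ with $|\langle hu_{x_j},u_{y_j}\rangle|>0.99$ for all $j$. This is uniform in $O$, and proves (ii).

Finally, if $|\langle h'u_x,u_y\rangle|$ and $|\langle hu_y,u_z\rangle|$ exceed $0.99$, then $|\langle hh'u_x,u_z\rangle|>0.9$. So the case $k=1$ gives (i).
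\end{proof}

\begin{lemma}\label{rigid}
Suppose $G$ acts nontrivially on a linked set $X$ through $\phi:G\to A\leq\Sym(X)$, where $\rho(a,1)\geq\frac13$ for all $a\in A\setminus\{1\}$. Then we cannot have $\sup_h\rho(W_h,A)=o(1)$.
\end{lemma}

\begin{proof}
Otherwise, let $\psi(h)$ be the element of $A$ nearest to $W_h$. By (i), $\psi$ is a homomorphism, and its kernel is open. By (iii), $\mu\{\phi(g)\neq\psi(h)\}=o(1)$. So the open subgroup $\phi^{-1}(\psi(H))$ has $\mu_G$-measure $1-o(1)$, and equals $G$ by \eqref{escape}. With the symmetric argument, this gives $\phi(G)=\psi(H)$. Passing to a simple quotient of this group yields (a), contrary to \S\ref{standing}.
\end{proof}

We now prove Proposition \ref{glue}. In the first three cases we fix $h$, write $W=W_h$, and approximate $W$ so as to contradict Lemma \ref{rigid}. All estimates are uniform in $h$.

\subsection{Regular actions}
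Let $X$ be a quotient group of $G$, and let $A$ consist of the left translations. By (ii), $W(x)x^{-1}=W(y)y^{-1}$ for a proportion $1-o(1)$ of the pairs $(x,y)$. Fixing a suitable $x$ shows that $\rho(W,A)=o(1)$.

If $|X|$ is bounded, then the linked set $X^{|X|}$ contains a regular orbit of the image of $G$, which we have just excluded.

\subsection{Affine actions}
Let $A$ be the affine group of $X$. Its nontrivial elements fix at most half of the points. Apply (ii) to $(x,x+v,x+w,x+v+w)$, with $x,v,w$ uniform and independent. For a suitable $x$, the map $f(v)=W(x+v)-W(x)$ is additive on a proportion $1-o(1)$ of all pairs. By Proposition \ref{BLR}, it agrees with a linear map outside $o(|X|)$ points. That map is injective on more than half of $X$, so it is invertible. Hence $\rho(W,A)=o(1)$.

\subsection{Projective actions}
Let $V=\mathbb F_q^n$. The cross ratio maps the set of quadruples of distinct collinear points equivariantly onto $\mathbb F_q\setminus\{0,1\}$, on which $G$ acts by field automorphisms. If this action were nontrivial, the orbit of a primitive element would contradict case (1). So $G$ acts through $A=\mathrm{PGL}(V)$. A nontrivial element of $A$ fixes at most $|\mathbb P^{n-2}(\mathbb F_q)|+1\leq\frac23|X|$ points.

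Choose $e\in V\setminus\{0\}$, $v,w\in V$ and $\lambda\in\mathbb F_q^*$ uniformly and independently. Condition on $v,w,v+w\notin\mathbb F_qe$, an event of probability $1-o(1)$. Apply (ii) to the nine points
$$[e],\quad[z],\quad[z+e]\qquad(z=v,\ w,\ v+w,\ \lambda v).$$
We can then fix $e$ so that, with conditional probability $1-o(1)$, some element of $A$ agrees with $W$ on all nine. Fix $e'$ with $W[e]=[e']$.

For $z\notin\mathbb F_qe$, suppose there is $a\in\mathrm{GL}(V)$ with
$$ae=e',\qquad[az]=W[z],\qquad[az+e']=W[z+e].$$
Then put $f(z)=az$. This does not depend on $a$: the second condition determines $az$ up to a scalar, and the third determines the scalar, because $az$ and $e'$ are independent. For all other $z$ put $f(z)=0$. By the choice of $e$, with probability $1-o(1)$ we have $f(v)\neq0$ and
$$f(v+w)=f(v)+f(w),\qquad f(\lambda v)=\lambda f(v),\qquad[f(v)]=W[v].$$

By Proposition \ref{BLR}, $f$ agrees with an additive map $F$ outside $o(|V|)$ points. Then $F(\lambda v)=\lambda F(v)$ for a proportion $1-o(1)$ of the pairs $(\lambda,v)$. For fixed $\lambda$, the solutions $v$ form a subgroup of $V$. Hence a proportion $1-o(1)$ of the $\lambda$ commute with $F$. These $\lambda$ form a subgroup of $\mathbb F_q^*$, so $F$ is linear. Its image contains more than half of the points of $\mathbb P(V)$, so it is invertible. Thus $\rho(W,A)=o(1)$.

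\subsection{Alternating actions}
By case (1) we may assume $n=|X|\to\infty$. We first turn $W$ into a true action on a set of nearly the same size, in the spirit of \cite{BC23}.

Consider Borel maps $f:H\to X$, with the distance between two maps being the Haar measure of the set where they differ. The group $H$ acts on them continuously and isometrically by $(hf)(k)=f(kh)$. Put $f_x(k)=W_kx$. The maps $f_x$ are at mutual distance $1$. By (i), there is a positive $\beta=o(1)$ such that
\begin{equation}\label{fx}
\frac1n\sum_{x\in X}\operatorname{dist}(hf_x,f_{W_hx})\leq\beta\qquad\text{for all }h\in H.
\end{equation}
Call $f$ \emph{near} if it is within $\frac1{10}$ of some $f_y$. Let $Z$ be the set of $x$ for which $hf_x$ is near with Haar probability at least $1-\sqrt\beta$. By \eqref{fx}, $|Z|\geq(1-10\sqrt\beta)n$.

Let $\Omega=\{hf_x:h\in H,\ x\in Z\}$. Any two elements of $\Omega$ are made near by a common translation, so their distance is at most $\frac15$ or at least $\frac45$. Being at distance at most $\frac15$ is therefore an $H$-invariant equivalence relation on $\Omega$. Let $Y$ be the set of classes. Given representatives of $r$ classes, some translation makes at least $(1-\sqrt\beta)r$ of them near, and to distinct $f_y$. Hence $|Y|\leq n/(1-\sqrt\beta)$. The stabilizers of points of $Y$ are open, and $Z$ injects into $Y$. Regard $Z$ as a subset of both $X$ and $Y$. By \eqref{fx} and (iii),
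\begin{equation}\label{agree}
|Y|\sim|Z|\sim n,\qquad\int\#\{x\in Z:gx\text{ and }hx\text{ are not the same point of }Z\}\,d\mu=o(n).
\end{equation}

If $B\subset Y$ is $H$-invariant, then \eqref{agree} gives $D(1_{B\cap Z})^2=o(n)$ in $\ell^2(X)$. By \eqref{P} for $G$, we get $\min\{|B|,|Y\setminus B|\}=o(n)$, uniformly in $B$. So one $H$-orbit has size $m\sim n$. Replace $Y$ by this orbit and $Z$ by its intersection with it; \eqref{agree} still holds.

Let $O$ be an $H$-orbit of $6$-tuples of distinct points of $Y$, and let $O'=O\cap Z^6$. Each coordinate of a random element of $O$ is uniform on $Y$. So \eqref{agree} gives $|O'|\sim|O|$, and $D(1_{O'})^2=o(|O'|)$ for the action of $G$ on the set $X^{(6)}$ of distinct $6$-tuples. This action is transitive, so \eqref{P} yields
$$|O'|\big(1-|O'|/|X^{(6)}|\big)=o(|O'|).$$
Thus $|O|\sim n^6\sim m^6$, and there is only one such orbit. By Theorem \ref{perm}(1), $H$ maps onto $\Alt(m)$ or $\Sym(m)$. This gives (d), contrary to \S\ref{standing}. Proposition \ref{glue} is proved.

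\section{Reduction of general finite actions}\label{descent}

\begin{proposition}\label{noset}
$G$ acts trivially on every linked $G$-set.
\end{proposition}

We start with simple normal subgroups.

\begin{lemma}\label{almost}
If a finite quotient $L$ of $G$ has a faithful linked representation $\tau$, then $L$ has no nonabelian simple normal subgroup.
\end{lemma}

\begin{proof}
Suppose $\Sigma$ is such a subgroup. Conjugation on the span of $\tau(\Sigma)$ is a faithful linked representation of $L/C_L(\Sigma)$. So we may assume $\Sigma\leq L\leq\Aut(\Sigma)$. By the classification, after passing to a subsequence we are in one of three cases.

\smallskip\noindent\textbf{Case 1: $|\Sigma|$ is bounded.} Under left multiplication, $\End(V_\tau)$ is a multiple of $\tau$, hence linked. The orbit $\tau(L)$ is linked by Lemma \ref{sets}(2). This contradicts Proposition \ref{glue}(1).

\smallskip\noindent\textbf{Case 2: $\Sigma=\Alt(n)$ with $n\to\infty$.} Apply Lemma \ref{sets}(2) to conjugation on $\End(V_\tau)$. It shows that the set of $3$-cycles is linked. The pairs of $3$-cycles whose supports share exactly one point map equivariantly onto $\{1,\dots,n\}$. This contradicts Proposition \ref{glue}(4).

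\smallskip\noindent\textbf{Case 3: $\Sigma$ is of Lie type and $|\Sigma|\to\infty$.} We may assume the rank is constant or tends to infinity. Let $P$ be a maximal parabolic subgroup, chosen in the second case as the stabilizer of a singular point. Let $Q$ be its unipotent radical, and let $E\subset\End(V_\tau)$ be the commutant of $\tau(Q)$.

The subspace $E$ is preserved by $N_L(P)$, but not by $\Sigma$. Indeed, otherwise all $\Sigma$-conjugates of $Q$, and hence $\Sigma$, would act trivially on $E$. But $E$ contains $\tau(z)$ for $1\neq z\in Z(Q)$, and $z$ is not central in $\Sigma$. So the stabilizer of $E$ meets $\Sigma$ in $P$, and therefore equals $N_L(P)$.

The orbit of the projection onto $E$ is thus isomorphic to the set $X$ of $L$-conjugates of $P$. There are boundedly many orbits on $X\times X$, so $X$ is linked by Lemma \ref{sets}(2). The $\Sigma$-orbits on $X$ form a linked transitive $G$-set of bounded size. By Proposition \ref{glue}(1), $\Sigma$ is transitive on $X$. Hence $L$ is faithful and primitive on $X$.

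If the rank is bounded, then $\log|L|=O(\log|X|)$. By Theorem \ref{perm}(3), a bounded power of $X$ contains a regular orbit of $L$, contradicting Proposition \ref{glue}(1).

Let the rank tend to infinity. Since $\Sigma$ is transitive on $X$, we have $L\leq\mathrm{P\Gamma L}(V)$, and $X$ is the set of singular points. We claim that $\mathbb P(V)$ is linked, which contradicts Proposition \ref{glue}(3). Let $v$ be a nonsingular vector, if there is one. Choose a singular $u$ not orthogonal to $v$, and a nonzero singular $z\in\langle u,v\rangle^\perp$. The planes $\langle v,u\rangle$ and $\langle v,u+z\rangle$ are hyperbolic, so each is spanned by two singular vectors, and they meet in $\langle v\rangle$. Thus the set of nonsingular points is an equivariant image of an invariant subset of $X^4$. The claim follows from Lemma \ref{sets}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{noset}]
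Suppose not. Passing to an orbit and then to a system of blocks, we get a linked primitive $G$-set $X$ with $|X|\geq2$. Let $L\leq\Sym(X)$ be the image of $G$, and let $N$ be a minimal normal subgroup of $L$. If $N$ is abelian, the action is affine, which Proposition \ref{glue}(2) excludes. So $N$ is a product of $m$ nonabelian simple groups, and $m\geq2$ by Lemma \ref{almost}.

By Lemma \ref{support} and Lemma \ref{sets}(1), the power set of $\{1,\dots,m\}$ is linked. Let $B$ be a system of at least two blocks in $\{1,\dots,m\}$ on which $G$ acts primitively. Then $B$ and its power set are linked. By Proposition \ref{glue}(1) and (4), $|B|\to\infty$ and the image of $G$ does not contain $\Alt(B)$. By Theorem \ref{perm}(2), this image has a regular orbit on the power set of $B$. This contradicts Proposition \ref{glue}(1).
\end{proof}

\section{Proof of Proposition \ref{key}}\label{proof}

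By an \emph{adjoint representation} of $G$ we mean the representation on $\fs_{\mathbb C}$ given by a homomorphism $G\to\Aut(\fs)$ whose image contains $\Int(\fs)$, where $\fs$ is a compact simple Lie algebra. It is irreducible and self-conjugate.

\begin{lemma}\label{adjoint}
Let $\pi$ be a nontrivial irreducible linked representation of $G$. Then $\pi(G)$ is infinite, and $\pi\otimes\bar\pi$ contains an adjoint representation.
\end{lemma}

\begin{proof}
Suppose $\dim\pi=1$. Then its partner is also a nontrivial character. If either character has bounded order, its powers show that a nontrivial cyclic quotient is a linked set, contradicting Proposition \ref{noset}. Otherwise (c) holds. So there are no nontrivial linked characters, and $\dim\pi\geq2$.

Let $L\neq1$ be the image of $G$ acting on $\End(V_\pi)$. Suppose $L$ is finite, and let $N$ be a minimal normal subgroup. If $N$ is nonabelian, it has at least two simple factors by Lemma \ref{almost}. These form a linked transitive set by Lemma \ref{support} and Lemma \ref{sets}(1), a contradiction.

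If $N$ is abelian, then by Proposition \ref{noset}, $G$ preserves each $N$-isotypic component of $\End(V_\pi)$. So $N$ is central in $L$. Take $z\in G$ with nontrivial image in $N$. Then $\pi(g)\pi(z)\pi(g)^{-1}=\chi(g)\pi(z)$ for a character $\chi$. This character occurs in $\End(V_\pi)$, and it is nontrivial because $\pi(z)$ is not scalar. This is again a contradiction.

So $L$ is infinite, and the identity component of $\pi(G)$ is not scalar. If this component were a torus, $G$ would permute its weight spaces transitively and nontrivially, contradicting Proposition \ref{noset}. Hence the Lie algebra of $\pi(G)$ has simple ideals. Their complexifications are orthogonal subspaces of $\End(V_\pi)$, so by Proposition \ref{noset} each is $G$-invariant. Any of them is an adjoint representation.
\end{proof}

Since $\gap(\mu)\to0$, some nontrivial irreducible representation $\Hom(V_\pi,V_\sigma)$ of $G\times H$ has a unit vector with $D=o(1)$. By Lemma \ref{linked}(2), $\pi$ is nontrivial and linked. Lemma \ref{adjoint} now gives a linked adjoint representation $\alpha:G\to\Aut(\fs)$. To finish, we show that no such $\alpha$ exists.

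Write $K=\alpha(G)$, and from now on let $\sigma$ be the partner of $\alpha$. By Lemma \ref{adjoint}, linked representations with finite image are trivial. Therefore
\begin{equation}\label{conn}
\text{in a linked representation of $K$, every $\Int(\fs)$-fixed vector is $K$-fixed.}
\end{equation}
Applying this to spaces of homomorphisms, we see that linked irreducible representations of $K$ remain irreducible under $\fs$, and are determined by their restrictions to $\fs$.

\subsection{The case of bounded dimension}\label{bounded}
We may assume $\fs$ and $K$ are fixed. Every irreducible representation of $K$ occurs in a tensor power of $\alpha$, so $K=\Int(\fs)$ by \eqref{conn}. Since the dimension is bounded, the operator $U$ of Lemma \ref{match} is unitary. So we may assume that $\sigma$ acts on $\fs_{\mathbb C}$ and
\begin{equation}\label{close}
\int\|\sigma(h)-\alpha(g)\|_2^2\,d\mu=o(1).
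\end{equation}

Like any closed subgroup of the unitary group $\mathcal U$ of $\fs_{\mathbb C}$, the group $K$ is the stabilizer of a vector $\xi$ in some representation of $\mathcal U$ \cite[Chapter III]{BtD85}. By \eqref{close} and \eqref{P}, there is a $\sigma(H)$-fixed vector $\xi_0$ within $o(1)$ of $\xi$. The compact submanifold $\mathcal U\xi$ has a unique point nearest to $\xi_0$. This point is fixed by $\sigma(H)$, and has the form $u\xi$ with $u\to1$. Replacing $\sigma$ by $u^{-1}\sigma u$, we keep \eqref{close} and obtain $\sigma(H)\subset K$.

The Lie algebra of $\sigma(H)$ is a $\sigma$-invariant subspace of $\fs$, and it is nonzero by Lemma \ref{adjoint}. Since $\sigma$ is irreducible, $\sigma(H)=K$. This gives (b), a contradiction.

\subsection{The case of unbounded dimension}
Now $\fs$ is $\mathfrak{su}(n)$, $\mathfrak{so}(n)$ or $\mathfrak{sp}(n)$, realized by anti-Hermitian $n\times n$ matrices, with $n\to\infty$. In the last two cases, let $\fs^+$ be the module of traceless complex matrices which are self-adjoint for the invariant bilinear form; then $\dim\fs^+\sim\dim\fs\sim n^2/2$. We use two classical facts, valid for large $n$ \cite{GW09}.
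\begin{itemize}
\item Each nontrivial constituent of $\fs_{\mathbb C}\otimes\fs_{\mathbb C}$ is $\fs_{\mathbb C}$, or $\fs^+$, or has dimension $\gg n^4$.
\item The invariant trilinear forms on $\fs_{\mathbb C}$, and on $\fs^+$, are spanned by $\tr(XYZ)$ and $\tr(XZY)$. These two forms are independent on $\mathfrak{su}(n)$. They are opposite and alternating on $\mathfrak{so}(n)$ and $\mathfrak{sp}(n)$. They are equal and symmetric on $\fs^+$.
\end{itemize}

By Lemma \ref{adjoint}, $\sigma\otimes\bar\sigma$ contains an adjoint representation $\beta:H\to\Aut(\fs')$. By \S\ref{bounded}, $\fs'$ is also classical, of degree $m\to\infty$. Let $\alpha_1$ be the partner of $\beta$. By Lemma \ref{linked}(3), it occurs in $(\alpha\oplus1)^{\otimes2}$. By \eqref{conn}, $\fs$ acts nontrivially in $\alpha_1$, so the differential of $\alpha_1$ embeds $\alpha$ in $\alpha_1\otimes\bar\alpha_1$. Using Lemma \ref{linked}(3) again, we find that $\sigma$ occurs in $(\beta\oplus1)^{\otimes2}$. The first fact now gives
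$$\dim\fs\sim\dim\sigma\geq(1-o(1))\dim\fs',\qquad\dim\fs'\sim\dim\alpha_1\geq(1-o(1))\dim\fs.$$
Hence $\dim\fs\sim\dim\fs'$, and $\sigma$ restricts to $\fs'_{\mathbb C}$ or $\fs'^+$. There is a nonzero alternating invariant in $\alpha^{\otimes3}$, and so also in $\sigma^{\otimes3}$ by Lemma \ref{linked}(4). Therefore $\sigma\cong\beta$.

In the same way, symmetric invariants show that $\fs$ is unitary if and only if $\fs'$ is. In all cases it follows that $n\sim m$. In the unitary case, the outer automorphism $X\mapsto-X^{t}$ changes the sign of the symmetric form, so $K=\mathrm{PU}(n)$ by \eqref{conn}. In the other cases $\Aut(\fs)$ is $\mathrm{PO}(n)$ or $\mathrm{PSp}(n)$. So if $\fs$ and $\fs'$ are of the same type, then (d) holds, a contradiction.

\subsection{Separating orthogonal and symplectic groups}
By symmetry, it remains to exclude $\fs=\mathfrak{so}(n)$ and $\fs'=\mathfrak{sp}(m)$ with $m\sim n$. We compare a third moment with a second moment, as in the Fourier analysis of the linearity test \cite{BCHKS96}.

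Give both algebras the Hilbert--Schmidt norm, and let $U:\fs_{\mathbb C}\to\fs'_{\mathbb C}$ be the partial isometry of Lemma \ref{match}. For an orthonormal basis $(X_a)$ of $\fs$, put
$$\xi=\sum_{a,b,c}\tr(X_aX_bX_c)\,X_a\otimes X_b\otimes X_c,\qquad C=\sum_aX_a\otimes U(X_a)\in\End(\mathbb C^n\otimes\mathbb C^m).$$
Define $\xi'$ in the same way for $\fs'$. Both tensors have real coefficients, and they span the respective spaces of invariants. The Killing forms are $(n-2)\tr(XY)$ and $(m+2)\tr(XY)$. So
$$\|\xi\|^2=\frac14\sum_{a,b}\|[X_a,X_b]\|_2^2=\frac{(n-2)\dim\fs}4\sim\frac{n^3}8,$$
and likewise $\|\xi'\|^2\sim n^3/8$. Since $\tr(C^3)=\langle U^{\otimes3}\xi,\xi'\rangle$, Lemma \ref{linked}(4) gives
\begin{equation}\label{moments}
|\tr(C^3)|\sim\frac{n^3}8,\qquad\text{while}\qquad\|C\|_2^2=\rank U\sim\frac{n^2}2.
\end{equation}

Let $C=\sum_js_jv_ju_j^*$ be a singular value decomposition, with $s_1\geq s_2\geq\cdots$. Let $R$ be the sum of the terms with $s_j\geq n/100$. There are $O(1)$ such terms. We claim that
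\begin{equation}\label{R}
\|R\|_2^2\leq\big(\tfrac14+o(1)\big)n^2.
\end{equation}

For unit vectors $x\in\mathbb C^n$ and $y\in\mathbb C^m$, we have
$$C(x\otimes y)=\sum_{i=1}^ne_i\otimes U(Z_i)y,\qquad Z_i=\sum_a\langle X_ax,e_i\rangle X_a.$$
By Bessel's inequality $\|Z_i\|_2\leq1$, so $\|C(x\otimes y)\|\leq\sqrt n$. Hence $|\langle x\otimes y,u_j\rangle|\leq\sqrt n/s_j$; that is, the Schmidt coefficients of $u_j$ are at most $\sqrt n/s_j$.

Let $\Theta$ be transposition in the first tensor factor. It is a unitary involution for the Hilbert--Schmidt inner product, and $\Theta C=-C$. The nonzero singular values of $\Theta(vu^*)$ are the products of a Schmidt coefficient of $u$ with one of $v$. So $\Theta R$ has operator norm $O(\sqrt n)$. As $R$ has trace norm $O(n)$, we get $|\langle\Theta R,R\rangle|=O(n^{3/2})$. Therefore
$$\|R\|_2^4=\big|\big\langle C,\tfrac12(R-\Theta R)\big\rangle\big|^2\leq\|C\|_2^2\big(\tfrac12\|R\|_2^2+O(n^{3/2})\big),$$
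which proves \eqref{R}.

Let $J$ be the standard symplectic matrix, so that $JY$ is symmetric for $Y\in\fs'_{\mathbb C}$. Then $(1\otimes J)C$ is a complex antisymmetric matrix with the same singular values as $C$. The nonzero singular values of such a matrix come in equal pairs. Hence $2s_1^2\leq\|R\|_2^2$ if $R\neq0$. In either case,
$$|\tr(C^3)|\leq\sum_js_j^3\leq\frac{\|R\|_2^3}{\sqrt2}+\frac n{100}\|C\|_2^2\leq\Big(\frac1{8\sqrt2}+\frac1{200}+o(1)\Big)n^3<\frac{n^3}{10}.$$
This contradicts \eqref{moments}. So the sequence of \S\ref{standing} does not exist, and Proposition \ref{key} is proved.

\section{Proof of the ``if'' part of Theorem \ref{main}}\label{examples}

In each case we construct a measure $\mu$ with Haar marginals and unit vectors $v$ with $\Av(v)=0$ and $D(v)$ arbitrarily small. Averaging $\mu$ with its image under inversion changes neither the marginals nor $D$. So we need not check symmetry.

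\smallskip\noindent\textbf{Case 1.} If $\phi,\psi$ map onto a nontrivial common quotient, take the Haar measure of the proper closed subgroup $\{\phi(g)=\psi(h)\}$.

\smallskip\noindent\textbf{Case 2.} The character group of $G$ has an element of infinite order, or elements of unbounded finite order. So there are characters $\chi_i$ such that, for each $k\neq0$, the sequence $\chi_i^k$ leaves every finite set. By Bessel's inequality, $\int_B\chi_i^k\to0$ for every Borel set $B$. By Weyl's criterion, $\chi_i$ becomes equidistributed on the circle conditionally on any fixed set of positive measure.

We construct inductively independent random variables $U_j$ on $G$, with $U_j$ uniform on the $j$-th roots of unity, and nontrivial characters $\chi_{i_j}$ with $\|\chi_{i_j}-U_j\|_{L^2}\leq6/j$. Given $U_1,\dots,U_{j-1}$, round $\chi_i$ to the nearest $j$-th root of unity. For large $i$, the result is nearly uniform on each atom of the partition defined by $U_1,\dots,U_{j-1}$. Since Haar measure on $G$ has no atoms, a change on a set of measure at most $j^{-2}$ makes it exactly uniform on each.

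Construct $U_j'$ and characters $\chi_j'$ on $H$ in the same way. The sequences $(U_j)$ and $(U_j')$ have the same law. So there is a coupling $\mu$ of the Haar measures under which they coincide. The nontrivial characters $\chi_{i_j}(g)\overline{\chi_j'(h)}$ then have $D\leq12/j$ on unit vectors.

\smallskip\noindent\textbf{Case 3.} We may assume that $n_i\leq m_i$ and that both sequences are strictly increasing. Let $A_n\subset\mathrm U(n)$ be $\Alt(n)$, $\mathrm U(n)$, $\mathrm{SO}(n)$ or $\mathrm{Sp}(n)$, according to the series, and let $\bar A_n$ be its image in $\mathrm{PU}(n)$. Each group of degree $n$ in the series is $\bar A_n$ or $\bar A_n\cup\bar A_nr$, where $r$ is a transposition or a reflection.

Every coset of $A_n$ in $A_m$ contains an element $u$ with $\rank(u-1)\leq4(m-n)$. To see this, return the last basis vectors to their places one at a time, using $3$-cycles or rotations in real, complex or quaternionic planes. Choose these representatives measurably. A Haar random element of $A_m$ then has the form $ua$, with $a$ Haar random in $A_n$. Consequently, the uniform measures on any coset of $\bar A_n$ and any coset of $\bar A_m$ as above have a coupling supported on pairs with unitary lifts $a,b$ satisfying
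\begin{equation}\label{rank}
\rank\big(b-(a\oplus1)\big)\leq4(m-n)+2.
\end{equation}

Let $K_i\supset\bar A_{n_i}$ be the given quotients of $G$. The image of $G$ in $\prod K_i$ contains $\prod\bar A_{n_i}$. Indeed, its closed commutator subgroup is a subdirect product of these pairwise nonisomorphic nonabelian simple groups, so Goursat's lemma applies. Thus, given the cosets in which they lie, the coordinates of a Haar random $g\in G$ are independent and uniform on those cosets. The same holds for $H$. Choose the two sequences of cosets independently, couple the $i$-th coordinates as in \eqref{rank}, independently in $i$, and lift to $G\times H$ using Haar measure on the kernels. This defines a coupling $\mu$ of the Haar measures.

Let $G$ and $H$ act by conjugation on $\End(\mathbb C^{n_i})$ and $\End(\mathbb C^{m_i})$. Let $\iota_i$ be the corner embedding of the first space into the second, so that $\|\iota_i\|_2=n_i$. If $b_0$ is the upper left $n_i\times n_i$ block of $b$, then by \eqref{rank}, almost surely
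$$\langle(g,h)\iota_i,\iota_i\rangle=|\tr(a^{-1}b_0)|^2=(1-o(1))n_i^2.$$
So $D(\iota_i)=o(n_i)$. The fixed subspace of each matrix algebra has dimension at most $2$, so $\|\Av(\iota_i)\|_2\leq\sqrt2$. Normalizing $\iota_i-\Av(\iota_i)$ gives the required vectors. This completes the proof of Theorem \ref{main}.

\begin{remark}
In \cite{GMM24}, a spectral gap means $\|T_\mu\|<1$, which is equivalent to $\gap(\mu*\mu)>0$. The measures above have Haar marginals, so Theorem \ref{main} holds unchanged with that definition.
\end{remark}

\end{document}
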